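\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\cL{{\mathcal L}}
\newcommand\cA{{\mathcal A}}
\newcommand\cR{{\mathcal R}}
\newcommand\cS{{\mathcal S}}
\newcommand\one{{\mathbf 1}}
\newcommand\ep{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Villani conjecture for very soft potentials]
{On the Villani conjecture for the homogeneous Boltzmann equation with very soft potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the homogeneous Boltzmann equation without angular cutoff for very soft potentials, $-2<\gamma\le-2s$. We prove that every measure solution whose initial datum is not a Dirac mass has a density at all positive times. The density has finite entropy if the datum has a moment of some positive order. No energy bound and no H-theorem are assumed. If $|\gamma+2s|$ is smaller than a positive constant and all moments are finite, every such solution belongs to the Schwartz space, which proves the Villani conjecture in a part of the very soft range. The main new ingredient is a maximum principle for the local temperature at all velocity scales.
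\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the Cauchy problem
\begin{equation}\label{bol}
\partial_t f=Q(f,f),\qquad f|_{t=0}=F_0,
\end{equation}
where $F_0$ is a probability measure on $\RR^3$ and
\[
Q(f,f)(v)=\int_{\RR^3}\int_{\mathbb S^2}|v-w|^\gamma b(\cos\theta)\{f(v')f(w')-f(v)f(w)\}\,d\sigma\, dw .
\]
Here
\[
v'=\frac{v+w}2+\frac{|v-w|}2\sigma,\qquad w'=v+w-v',\qquad \cos\theta=\frac{v-w}{|v-w|}\cdot\sigma .
\]
After the usual symmetrization, $b$ is supported in $0<\theta\le\pi/2$. We assume that for some $0<s<1$ and $K\ge1$,
\begin{equation}\label{ang}
K^{-1}\le\theta^{2+2s}b(\cos\theta)\le K,\qquad \lim_{\theta\to0}\theta^{2+2s}b(\cos\theta)\ \text{ exists}.
\end{equation}
A repulsive potential $|x|^{1-q}$ gives $s=1/(q-1)$ and $\gamma=1-4s$. We work with very soft potentials:
\begin{equation}\label{range}
-2<\gamma\le-2s,\qquad\text{that is,}\qquad \ep:=-\gamma-2s\in[0,2-2s).
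\end{equation}
For inverse power laws this means $7/3<q\le3$.

Dirac masses are stationary solutions of \eqref{bol}. Villani conjectured that every other measure is regularized at once. For $\gamma=0$ this was proved by Morimoto and Yang \cite{MY}; see also \cite{MWY1}, and \cite{TW} for the Debye--Yukawa kernel. Fournier \cite{F} obtained a density with finite entropy for $s<1/2$ and $\gamma+2s>0$. His result covers all solutions with the natural moment bounds if $\gamma>0$, and one suitably constructed solution if $\gamma\le 0$. Morimoto, Wang and Yang \cite{MWY2} constructed measure solutions for hard and soft potentials and proved their smoothness for hard and moderately soft ones. The regularity theory for weak solutions behind this, due to \cite{AMUXY}, requires $\gamma+2s>0$.

For $\gamma+2s<0$ the known regularity results start from more information. Solutions with finite entropy dissipation were constructed in \cite{V}. They have some fractional regularity \cite{ADVW}, and suitable ones have few singular times \cite{GIS}. The monotonicity of the Fisher information \cite{ISV} gives global smooth solutions for regular data, and for data in a critical Sobolev space \cite{DGJ}. Uniqueness is known under integrability conditions \cite{FG,DGJ} that a general measure solution need not satisfy.

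The difficulty is one of scaling. A cluster of mass $m$ and radius $r$ is spread by the rest of the gas at the rate $r^{-2s}$, and it collides with itself at the rate $mr^\gamma$. If $m\gg r^{\ep}$, the self-interaction dominates and the equation is not a perturbation of a fractional heat equation. For smooth solutions such clusters are controlled by the Fisher information. For a measure solution this quantity may be infinite, the H-theorem is not available, and no uniqueness theorem transfers estimates from approximate solutions. A singular part could thus conceivably sustain itself. We show that it cannot.

We first fix the notion of solution. For $z=v-w\neq0$, let $\nu_z$ be the image of $|z|^\gamma b(\cos\theta)d\sigma$ under $\sigma\mapsto y=v'-v$. Put
\[
L_w\varphi(v)=\int\big(\varphi(v+y)-\varphi(v)\big)\,\nu_{v-w}(dy),\qquad
\cL\varphi(v,w)=L_w\varphi(v)+L_v\varphi(w),
\]
where the azimuth around $z$ is integrated first, and put $\cL\varphi(v,v)=0$. Under \eqref{range}, $\cL\varphi$ is bounded and continuous on $\RR^6$ for every $\varphi\in C^2_b(\RR^3)$; see the Appendix. Hence no moment is needed in the following definition.

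\begin{defi}
A measure solution of \eqref{bol} is a weakly continuous family $(F_t)_{t\ge0}$ of probability measures such that, for all $\varphi\in C_b^2(\RR^3)$,
\begin{equation}\label{weak}
\frac{d}{dt}\int\varphi\,dF_t=\frac12\iint\cL\varphi(v,w)\,dF_t(v)\,dF_t(w).
\end{equation}
\end{defi}

For existence we refer to \cite{V,MWY2}. Our main result applies to all measure solutions, however they are obtained. We fix a compact interval $I\subset(0,1)$ containing $s$.

\begin{theo}\label{main}
Assume \eqref{ang} and \eqref{range}. Let $F_t$ be any measure solution such that $F_0$ is not a Dirac mass, and let $0<t_0<T<\infty$.

\textup{(i)} For every $t>0$ the measure $F_t$ has a density $f(t)$. If $\int|v|^\alpha dF_0<\infty$ for some $\alpha>0$, then there are $\delta>0$ and $p>1$ such that
\[
\sup_{t_0\le t\le T}\Big(\|f(t)\|_{B^\delta_{1,\infty}}+\|f(t)\|_{L^p}+\int f(t)|\log f(t)|\,dv\Big)<\infty .
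\]

\textup{(ii)} There is $\ep_0>0$, depending only on $K$ and $I$, with the following property. If $\gamma+2s>-\ep_0$ and all moments of $F_0$ are finite, then $f\in L^\infty([t_0,T];\cS(\RR^3))$.
\end{theo}

Part (i) extends the conclusion of \cite{F} to all solutions in the whole range \eqref{range}. Part (ii) is the Villani conjecture beyond the scaling threshold $\gamma+2s=0$. For inverse power laws $\theta^{2+2s}b$ is positive and jointly continuous in $(\theta,q)$, so $K$ is locally uniform in $q$. Therefore (ii) covers $q=3$ and an interval of exponents below $3$.

The theorem does not settle the conjecture completely. We do not compute $\ep_0$, we do not prove $C^\infty$ regularity in the rest of \eqref{range}, and we do not treat $\gamma\le-2$, where $\cL\varphi$ is no longer continuous.

The proof rests on two non-concentration estimates. Write $\la v\ra=(1+|v|^2)^{1/2}$, let $B(x,r)$ be the open ball, and let $B_r=B(0,r)$. We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ if also $Y\lesssim X$. Fix a smooth, radial, radially nonincreasing function $\chi$ with
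\[
\chi(u)=1\ \text{ for }|u|\le1,\qquad \chi(u)=|u|^{2s-4}\ \text{ for }|u|\ge2,
\]
whose derivatives are bounded uniformly for $s\in I$. The first estimate says that the gas, seen through a small window of size $r$, has temperature at least a fixed multiple of $r^2$.

\begin{lemm}\label{temp}
There are $\lambda_0,\ep_0\in(0,1)$, depending only on $K$ and $I$, with the following property. For $F_t$ and $T$ as in Theorem \ref{main} there are $c_0,r_0\in(0,1]$ such that, for all $t\in[0,T]$, $x\in\RR^3$ and $0<r\le r_0$,
\begin{equation}\label{cone}
\int\big(|v-x|^2-\lambda r^2\big)\,\chi\Big(\frac{v-x}r\Big)\,dF_t(v)\ge0,\qquad
\lambda=\min\Big\{\lambda_0,\frac{c_0t}{r^{2s}\la x\ra^{\ep}}\Big\}.
\end{equation}
Moreover, uniformly for $t\in[t_0,T]$, $x\in\RR^3$ and $r>0$,
\begin{equation}\label{frost}
F_t(B(x,r))\lesssim\big(r\la x\ra^{\ep/2s}\big)^{\ep_0}.
\end{equation}
\end{lemm}

If $\ep<\ep_0$, then \eqref{frost} excludes the clusters described above. For larger $\ep$ it does not, but the second estimate shows that they carry little mass.

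\begin{lemm}\label{good}
Let $0<\kappa\le s$ and $\ep+\kappa<2-2s$. There is $a\in(0,1/4)$ with the following property. For all sufficiently small $\rho$ and all $t\in[t_0,T]$ there is a Borel set $G\subset B_{\rho^{-a}}$ such that $F_t(B_{\rho^{-a}}\setminus G)\lesssim\rho^a$ and
\begin{equation}\label{pot}
\int|v-w|^{-\ep-\kappa}\,dF_\tau(w)\lesssim\rho^{-2}\qquad\text{if }\ \dist(v,G)<\rho,\quad t-\rho^3\le\tau\le t .
\end{equation}
\end{lemm}

We now deduce the theorem from these lemmas and the estimates in the Appendix. We freeze the coefficients over a short time, a method due to \cite{FP,DR} and applied to the Boltzmann equation in \cite{F}.

\begin{proof}[Proof of Theorem \ref{main}]
Constants may depend on the solution, $t_0$ and $T$. Fix $\kappa$ as in Lemma \ref{good}; for part (ii) we also require $\ep+\kappa<\ep_0$. Let $\zeta$ be a real even Schwartz function with $\hat\zeta$ supported in $\{1/2\le|\xi|\le2\}$ and $\sum_{j\in\mathbb Z}\hat\zeta(2^j\xi)=1$ for $\xi\ne0$. Put $\zeta_h=h^{-3}\zeta(\cdot/h)$. For small $h$, set
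\[
\ell=h^{s/2},\qquad \rho=\ell^{\kappa/8},\qquad \tau_1=h^{2s}\rho^{-5}.
\]
Then $h\le \ell^2$, $\ell\le\rho^8$ and $\tau_1\ell^{-2}\le\rho^3$. Fix $t\in[t_0,T]$.

\emph{Step 1: frozen test functions.} Let $u$ be measurable, with $|u|\le1$, and vanishing outside $B_{1/\rho}$. Let $Q_k$ be those cubes of a grid of side $\ell$ that meet $\{u\neq0\}$, and pick $x_k\in Q_k\cap\{u\ne0\}$. Define
\begin{equation}\label{Tz}
T_z\psi(v)=\int_{|y|\le\ell}\big(\psi(v+y)-\psi(v)\big)\nu_z(dy),\qquad
\cA_k(\tau)=\int_{|x_k-w|>\ell}T_{x_k-w}\,dF_\tau(w).
\end{equation}
Each $\cA_k(\tau)$ is the generator of a L\'evy process. Let $\psi_k$ solve
\[
\partial_\tau\psi_k+\cA_k(\tau)\psi_k=0\quad\text{on }[t-\tau_1,t],\qquad \psi_k(t)=\zeta_h*(u\one_{Q_k}).
\]
Then $\psi_k(\tau)$ is the convolution of $\psi_k(t)$ with a probability measure, and its spectrum lies in $\{1/2\le h|\xi|\le2\}$. Put $e_k(v)=\la(v-x_k)/\ell\ra^{-N}$ with $N$ large. By \eqref{small}, $|\cA_ke_k|\lesssim\ell^\gamma e_k\le \ell^{-2}e_k$. Since $\tau_1\ell^{-2}\le1$, Gronwall's lemma gives
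\begin{equation}\label{psik}
|\nabla^j\psi_k(\tau,v)|\lesssim h^{-j}e_k(v),\qquad j\le3 .
\end{equation}

For $1/2\le h|\xi|\le2$, keep only the jumps $|y|\le h/2$ in the symbol of $-\cA_k(\tau)$. By \eqref{nu} its real part is at least
\[
c\,h^{-2s}\int_{|x_k-w|>\ell}|x_k-w|^{-\ep-2}\dist(w,x_k+\RR\xi)^2\,dF_\tau(w)\gtrsim h^{-2s}\rho^4,
\]
where we used \eqref{line} and $|x_k|\le1/\rho$. Hence $\|\psi_k(t-\tau_1)\|_{L^\infty}\lesssim h^{-3}e^{-c/\rho}$. The function $\psi=\sum_k\psi_k$ is therefore $O(h^\infty)$ at time $t-\tau_1$.

Testing \eqref{weak} with $\psi$, we obtain
\begin{equation}\label{duh}
\int u\,(\zeta_h*F_t)\,dv=O(h^\infty)+\int_{t-\tau_1}^t\iint\cR\,dF_\tau(v)\,dF_\tau(w)\,d\tau,
\end{equation}
where
\[
\cR=\tfrac12\one_{|v-w|\le h}\cL\psi(v,w)+\one_{|v-w|>h}L_w\psi(v)-\sum_k\one_{|x_k-w|>\ell}\,T_{x_k-w}\psi_k(v).
\]
The jumps $|y|>\ell$ contribute $O(\ell^{-2})$ to $\cR$. To the remaining part we apply Lemma \ref{freeze} and \eqref{psik}, for each $k$. Since $\tau_1h^{-2s}\ell^\kappa=\rho^3$, this gives
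\begin{equation}\label{R}
\tau_1|\cR|\lesssim\rho^3\Big(1+e(v)\max\{h,|v-w|\}^{-\ep-\kappa}\Big),\qquad e=\sum_ke_k^{1/2}\lesssim1 .
\end{equation}

\emph{Step 2: proof of \textup{(i)}.} Take $G$ from Lemma \ref{good}, let $G'$ be its $\ell$-neighbourhood, and let $u$ vanish outside $G'$. If $\dist(v,G)<\rho$, we integrate \eqref{R} in $w$ by means of \eqref{pot}. Otherwise $e(v)\lesssim(\ell/\rho)^{N/2-3}\le h^2$ for $N$ large. Thus \eqref{duh} yields $\|\zeta_h*F_t\|_{L^1(G')}\lesssim\rho$.

Put $R=\rho^{-a}/2$. On $B_R\setminus G'$, the parts of $F_t$ in $G$ and outside $B_{2R}$ contribute at most $\int_{|y|\ge\ell}|\zeta_h|\lesssim h/\ell$ to the $L^1$ norm. The rest of $F_t$ has mass $O(\rho^a)$. Consequently,
\[
\|\zeta_h*F_t\|_{L^1(B_R)}\lesssim\rho^a .
\]
The Littlewood--Paley series of $F_t$ therefore converges in $L^1_{\rm loc}$, and $F_t$ has a density.

If $F_0$ has a moment of order $\alpha$, Proposition \ref{basic} gives $\|\zeta_h*F_t\|_{L^1(B_R^c)}\lesssim R^{-\alpha}+h$. So $\|\zeta_h*F_t\|_{L^1}\lesssim h^\delta$ for some $\delta>0$, which is the Besov bound. Interpolation with $\|\zeta_h*F_t\|_{L^\infty}\lesssim h^{-3}$ gives the $L^p$ bound for $p<1+\delta/3$. Together with the moment, it bounds $\int f|\log f|$.

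\emph{Step 3: proof of \textup{(ii)}.} Interpolating \eqref{frost} with the moments, we get $F_\tau(B(x,r))\lesssim r^{a'}$ for every $a'<\ep_0$, uniformly in $x$. Hence
\begin{equation}\label{riesz}
\sup_{t_0/2\le\tau\le T}\ \sup_{v}\int|v-w|^{-\ep-\kappa}dF_\tau(w)<\infty .
\end{equation}
Suppose that $f$ is bounded in $B^\varsigma_{1,\infty}$ on $[t_0/2,T]$ for some $\varsigma>0$. Split $F_\tau=F^\flat+F^\sharp$ by a smooth Fourier cutoff, so that $F^\flat$ has spectrum in $\{h|\xi|\le1/8\}$ and $\|F^\sharp\|_{L^1}\lesssim h^\varsigma$.

We claim that $\iint\cR\,dF^\flat dF^\flat=0$. The terms containing $T_{x_k-w}\psi_k$ vanish after integration in $v$, because the spectra are disjoint. By symmetry the other terms add up to $\frac12\iint\cL\psi\,dF^\flat dF^\flat$. For fixed $z$, the function $w\mapsto\cL\psi(w+z,w)$ has spectrum in $\{h|\xi|\ge1/2\}$, while $F^\flat(w+z)F^\flat(w)$ has spectrum in $\{h|\xi|\le1/4\}$. This proves the claim.

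We may thus replace $F_\tau\otimes F_\tau$ in \eqref{duh} by $F^\sharp\otimes F_\tau+F^\flat\otimes F^\sharp$. The measure $|F^\flat|$ is dominated by a multiple of an average of translates of $F_\tau$, so it also satisfies \eqref{riesz}. Then \eqref{R} gives
\[
\|\zeta_h*F_t\|_{L^1(B_{1/\rho})}\lesssim\rho^3h^\varsigma .
\]
Outside $B_{1/\rho}$ the norm is $O(h^\infty)$, since all moments are finite. So $f$ is bounded in $B^{\varsigma+3s\kappa/16}_{1,\infty}$ on $[t_0,T]$. As $t_0$ is arbitrary, we can start from (i) and iterate. All derivatives of $f$ are then bounded in $L^1$, and interpolation with the moments gives (ii).
\end{proof}

Step 3 shows that, in the whole range \eqref{range}, the bound \eqref{riesz} is all that is missing for smoothness when the moments are finite.

Lemmas \ref{temp} and \ref{good} are proved in Section \ref{s2}. The Appendix contains the estimates on the collision operator and some elementary properties of measure solutions. It does not depend on the other sections.

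\section{Non-concentration estimates}\label{s2}

However fast a cluster collides with itself, these collisions conserve its energy. Collisions with particles outside the cluster, on the other hand, heat it. We first turn this observation into a maximum principle. We then distinguish dilute scales, where distant particles dominate the collision rate, from dense scales, where nearby particles matter. Below a dilute scale all scales are dilute. At a dense scale a fixed fraction of the mass lies in a dilute region of the next scale.

Throughout, $r_0$ is the constant in \eqref{point}. That estimate gives $c_*>0$, depending on the solution and on $T$, such that
\begin{equation}\label{far}
\int_{|w-x|\ge3r}\Big\la\frac{w-x}r\Big\ra^{-\ep}dF_t(w)\ge c_*r^\ep\la x\ra^{-\ep},\qquad t\le T,\quad r\le r_0 .
\end{equation}

\subsection{A maximum principle for the local temperature}

Here we prove Lemma \ref{temp}. All constants other than $c_0,c_*,r_0$ depend only on $K$ and $I$. Put $g(u)=|u|^2\chi(u)$. For $j\le3$, the derivatives $\nabla^jg$ and $\nabla^j\chi$ are $O(\la u\ra^{2s-2-j})$, and $g\sim\la u\ra^{2s-2}$ outside $B_{1/2}$.

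\begin{lemm}\label{static}
There are $\lambda_1,c_1,C_1>0$ with the following property. Let $0<\lambda\le\lambda_1$, and let $\mu$ be a finite positive measure with $\int g\,d\mu\le\lambda\int\chi\,d\mu$. Put
\[
m=\mu(B_{1/2}),\qquad H=\int_{|w|\ge3}\la w\ra^{-\ep}d\mu .
\]
Then $\int\chi\,d\mu\le2m$, and
\[
\frac12\iint\cL(g-\lambda\chi)\,d\mu\,d\mu\ge c_1mH-C_1\lambda^{3/2}m^2 .
\]
\end{lemm}

\begin{proof}
Outside $B_{1/2}$ we have $\chi\le4g$. So for $\lambda\le1/8$ we get $\int\chi\,d\mu\le2m$ and $\int g\,d\mu\le2\lambda m$. It follows that
\begin{equation}\label{conseq}
\int_{B_{1/2}}|v|\,d\mu\le\sqrt{2\lambda}\,m,\qquad
H':=\int_{|w|\ge1/2}\la w\ra^{-\ep}d\mu\le H+C\lambda m .
\end{equation}
Let $\varphi=g-\lambda\chi$. We consider three kinds of pairs.

If $|v|,|w|<1/2$, then $v',w'\in B_1$, where $\varphi=|u|^2-\lambda$. By conservation of energy, $\cL\varphi(v,w)=0$.

If $|v|,|w|\ge1/2$, Lemma \ref{weight} gives $|\cL\varphi|\lesssim g(v)\la w\ra^{-\ep}+g(w)\la v\ra^{-\ep}$. These pairs contribute at least $-C\lambda mH'$.

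It remains to treat $|v|<1/2\le|w|$. Consider first a particle at rest. Then $|v'|^2+|w'|^2=|w|^2$, and since $\chi$ is nonincreasing,
\[
g(v')+g(w')-g(w)\ge|v'|^2\big(\chi(v')-\chi(w)\big)\ge0 .
\]
Hence $\cL g(0,w)\ge0$ for all $w$. If $|w|\ge2$, then $\chi(w)\le1/4$, and the jumps with $|v'|\le1$ give $\cL g(0,w)\gtrsim|w|^{-\ep}$ by \eqref{nu}. For general $v\in B_{1/2}$ we write $\cL g(v,w)=\cL[g(\cdot+v)](0,w-v)$ and apply Lemma \ref{weight} to $g(\cdot+v)-g$ and to $\chi$. This yields
\[
\cL\varphi(v,w)\ge\big(c\,\one_{|w|\ge3}-C|v|-C\lambda\big)\la w\ra^{-\ep}.
\]
Adding the three contributions, we obtain the lower bound $cmH-C\sqrt\lambda\,mH'$. The lemma follows from \eqref{conseq} when $\lambda_1$ is small.
\end{proof}

The error term in Lemma \ref{static} is harmless if $H\gtrsim\lambda m$. We will get this bound from \eqref{cone} itself, used at a larger scale.

\begin{proof}[Proof of Lemma \ref{temp}]
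Fix $x$, and let $\lambda=\lambda(t,r)$ be as in \eqref{cone}, with $\lambda_0\le\lambda_1$ and $c_0$ to be chosen. For $\delta>0$ put
\[
\Phi(t,r)=\int(g-\lambda\chi)\Big(\frac{v-x}r\Big)dF_t(v)+\frac\delta{r^2}.
\]
This function is continuous. It is positive for $t=0$, and also for $r^2\le\delta$. Suppose that it is not positive on all of $[0,T]\times(0,r_0]$. Then there are a first time $t>0$ and a radius $r$ with $\Phi(t,r)=0$, and $\Phi(t,\cdot)\ge0$ on $(0,r_0]$.

Let $\mu$ be the image of $F_t$ under $v\mapsto(v-x)/r$. Then
\begin{equation}\label{touch}
\int g\,d\mu+\frac\delta{r^2}=\lambda\int\chi\,d\mu .
\end{equation}
So Lemma \ref{static} applies, and $m>0$. Let $C_2=1/\min_{|u|\le3}\chi$ and define $N$ by $N^{2-2s}=C_2+2$. We claim that, if $c_0$ is small enough,
\begin{equation}\label{outer}
H\ge c_2\lambda m
\end{equation}
with $c_2$ depending only on $I$.

Assume first that $Nr\le r_0$. We have $N^2\Phi(t,Nr)\ge0$, $\lambda(t,Nr)\ge N^{-2s}\lambda$ and $\chi(u/N)\ge\chi(u)$. With \eqref{touch} this gives
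\[
\int|u|^2\chi(u/N)\,d\mu\ge N^{2-2s}\lambda\int\chi\,d\mu-\frac\delta{r^2}\ge(C_2+1)\lambda\int\chi\,d\mu .
\]
The ball $B_3$ contributes at most $C_2\int g\,d\mu\le C_2\lambda\int\chi\,d\mu$ to the left side. Outside this ball $|u|^2\chi(u/N)\lesssim\la u\ra^{2s-2}\le\la u\ra^{-\ep}$, and \eqref{outer} follows.

If $Nr>r_0$, then $H\ge c_*(r_0/N)^\ep\la x\ra^{-\ep}$ by \eqref{far}, whereas $\lambda m\le c_0T(N/r_0)^{2s}\la x\ra^{-\ep}$. So \eqref{outer} holds for small $c_0$, independently of $x$ and $\delta$.

Now choose $\lambda_0$ with $C_1\sqrt{\lambda_0}\le c_1c_2/2$. By Lemma \ref{static}, \eqref{outer} and \eqref{far}, the left time derivative of $\Phi$ at $(t,r)$ is at least
\[
\frac{c_1}2r^\gamma mH-2m\,c_0r^{-2s}\la x\ra^{-\ep}\ge\Big(\frac{c_1c_*}2-2c_0\Big)m\,r^{-2s}\la x\ra^{-\ep}.
\]
This is positive for small $c_0$, which contradicts the choice of $t$. Letting $\delta\to0$ proves \eqref{cone}.

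For \eqref{frost}, put $W(r)=\int\la(v-x)/r\ra^{2s-2}dF_t$. With $u=(v-x)/r$ we have
\[
rW'(r)\sim\int g(u)\,dF_t,\qquad W(r)\sim\int(g+\chi)(u)\,dF_t .
\]
Let $r_1$ be the largest $r\le r_0$ for which $\lambda=\lambda_0$. By \eqref{cone}, $rW'\ge\ep_0W$ on $(0,r_1]$, where $\ep_0=c\lambda_0$. Hence $W(r)\le(r/r_1)^{\ep_0}$. Since $r_1\gtrsim\la x\ra^{-\ep/2s}$ for $t\ge t_0$, \eqref{frost} follows.
\end{proof}

\subsection{Dilute scales}

Fix exponents with $\ep+\kappa<\beta_1<\beta<2-2s$. From now on, constants may depend on them and on the kernel. Put
\[
A(t,x,r)=\int\Big\la\frac{v-x}r\Big\ra^{-\ep}dF_t,\qquad
M(t,x,r)=\int\Big\la\frac{v-x}r\Big\ra^{-\beta}dF_t,\qquad
\Theta=\frac MA\le1 .
\]
The quantity $r^\gamma A$ is the rate of jumps of size $r$ near $x$. The ratio $\Theta$ is small when this rate comes mostly from distant particles. If $x$ is moved by at most $2r$, each of $A,M,\Theta$ changes by at most an absolute factor $C_*$. For $\delta\le1$ we also have
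\begin{equation}\label{Amono}
A(t,x,\delta r)\ge\delta^\ep A(t,x,r).
\end{equation}

We call $(t,x,r)$ \emph{admissible} if
\[
t\le T,\qquad r\le r_0,\qquad r^{2s}\la x\ra^\ep\le t\min\{c_*,c_0/\lambda_0\}.
\]
In this case $\lambda=\lambda_0$ in \eqref{cone}, and \eqref{far} gives $r^2\le(r^\gamma A)^{-1}\le t$, where $A=A(t,x,r)$. For $-1\le\tau\le0$, let $\mu_\tau$ be the image of $A^{-1}F_{t+\tau/(r^\gamma A)}$ under $v\mapsto(v-x)/r$. This \emph{normalized solution} satisfies \eqref{weak}, and
\[
\int\la u\ra^{-\ep}d\mu_0=1,\qquad \int\la u\ra^{-\beta}d\mu_0=\Theta .
\]
By Lemma \ref{weight}, the logarithmic time derivatives of both integrals are bounded by $C\int\la u\ra^{-\ep}d\mu_\tau$. Hence there is a constant $\tau_0\in(0,1)$ such that
\begin{equation}\label{slow}
\frac12\le\int\la u\ra^{-\ep}d\mu_\tau\le2,\qquad \int\la u\ra^{-\beta}d\mu_\tau\le2\Theta\qquad(-\tau_0\le\tau\le0).
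\end{equation}

The next statement is an $\varepsilon$-regularity lemma in the spirit of \cite{CKN}.

\begin{lemm}\label{dilute}
There is $\vartheta_0>0$ with the following property. If $(t,x,r)$ is admissible and $\Theta(t,x,r)\le\vartheta_0$, then
\[
\int|w-x|^{-\ep-\kappa}dF_t(w)\lesssim r^{-2}.
\]
\end{lemm}

\begin{proof}
Let $0<\delta\le1/2$. For $\delta\le\varrho\le1$ put $\varrho_v=(\varrho^2+|v|^2)^{1/2}$ and $\psi(v)=\varrho_v^{-\beta}$. Consider a pair with $\varrho_v\le\varrho_w$. By scaling, Lemma \ref{weight} gives
\[
|\cL\psi(v,w)|\lesssim\varrho_v^{-\beta-2s}\varrho_w^{-\ep}.
\]
If $\varrho_w\ge N_1\varrho_v$ with $N_1$ a large constant, then $|v-w|\sim\varrho_w$. In this case Lemmas \ref{super} and \ref{weight} give
\[
L_w\psi(v)\le-c\varrho_v^{-\beta-2s}\varrho_w^{-\ep},\qquad
|L_v\psi(w)|\lesssim\varrho_w^{-\beta-2s-\ep},
\]
and the first term absorbs the second. Therefore
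\[
\frac12\iint\cL\psi\,d\mu_\tau d\mu_\tau\le\int\varrho_v^{-\beta-2s}Z(v)\,d\mu_\tau(v),
\]
where
\[
Z(v)=C\int_{\varrho_v\le\varrho_w<N_1\varrho_v}\varrho_w^{-\ep}d\mu_\tau(w)-c\int_{\varrho_w\ge N_1\varrho_v}\varrho_w^{-\ep}d\mu_\tau(w).
\]

Let $-\tau_0\le\tau\le0$. By \eqref{slow}, $Z(v)\le C$ when $\varrho_v>1$, and $\mu_\tau(B_{N_1})\lesssim\Theta$. When $\varrho_v\le1$, we thus have
\[
Z(v)\le C\delta^{-\ep}\Theta-c\Big(\frac12-C\Theta\Big)\le-\frac c4,
\]
provided that $\Theta\le\vartheta_0$, where $\vartheta_0$ depends on $\delta$.

Now let $\varrho$ depend on time through $\varrho^{2s}=\delta^{2s}+c'|\tau|$. Then $\partial_\tau\psi\le Cc'\varrho_v^{-\beta-2s}$. For a small constant $c'$, independent of $\delta$, we have $\varrho\le1$ and
\[
\frac d{d\tau}\int\psi\,d\mu_\tau\lesssim\int_{\varrho_v>1}\varrho_v^{-\beta-2s}d\mu_\tau\lesssim\Theta .
\]
At $\tau=-\tau_0$ we have $\varrho\gtrsim1$, so $\int\psi\,d\mu_\tau\lesssim\Theta$ there. Integrating up to $\tau=0$, we find
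\[
M(t,x,\delta r)\le C_0\delta^\beta M(t,x,r),
\]
with $C_0$ independent of $\delta$.

Fix $\delta$ so that $C_0\delta^\beta\le\delta^{\beta_1}$; this also fixes $\vartheta_0$. By \eqref{Amono}, $\Theta(t,x,\delta r)\le\Theta(t,x,r)$, so the argument can be repeated at all scales $\delta^jr$. It follows that $F_t(B(x,r'))\lesssim(r'/r)^{\beta_1}$ for $r'\le r$. Since $\ep+\kappa<\beta_1<2$, the lemma follows.
\end{proof}

\subsection{Dense scales}

At a dense scale, Lemma \ref{temp} forces collisions to fill every smaller ball. The proof is a uniform version of the support argument in \cite{PW,F}.

\begin{lemm}\label{dense}
For all $\vartheta,\delta\in(0,1)$ there is $c>0$ with the following property. If $(t,x,r)$ is admissible and $\Theta(t,x,r)\ge\vartheta$, then
\[
F_t(B(y,\delta r))\ge cM(t,x,r)\qquad\text{for all }|y-x|\le2r .
\]
\end{lemm}

\begin{proof}
Otherwise there are normalized solutions $\mu^n_\tau$ with $\int\la u\ra^{-\beta}d\mu_0^n\ge\vartheta$, and points $|y_n|\le2$ with $\mu_0^n(B(y_n,\delta))\to0$. Along a subsequence, $\mu^n_0$ converges vaguely to a measure $\mu$ whose support is not $\RR^3$. Since $\int\la u\ra^{-\ep}d\mu^n_0=1$ and $\beta>\ep$, the integrals of continuous functions that are $O(\la u\ra^{-\beta})$ converge as well. In particular $\mu\ne0$.

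For $u_0\in\RR^3$ we apply \eqref{cone} with centre $x+ru_0$ and pass to the limit:
\[
\int g(u-u_0)\,d\mu\ge\lambda_0(1+|u_0|)^{-\ep}\int\chi(u-u_0)\,d\mu .
\]
So $\mu$ is not concentrated at one point. By the geometric fact \eqref{geo}, there are distinct $u_1,u_2\in\supp\mu$ and a point $u'\notin\supp\mu$ on the sphere with diameter $[u_1,u_2]$.

Choose nonnegative $\varphi,\tilde\varphi\in C_c^\infty$, supported away from $\supp\mu$, with $\varphi(u')>0$ and $\tilde\varphi=1$ on $\supp\varphi$. Then $\cL\varphi(u_1,u_2)>0$, and $\cL\varphi(v,w)\ge0$ whenever $v,w\notin\supp\varphi$. By continuity and Lemma \ref{weight}, there are nonnegative $\varphi_1,\varphi_2\in C_c^\infty$ with $\varphi_i(u_i)>0$ such that
\[
\cL\varphi(v,w)\ge\varphi_1(v)\varphi_2(w)-C\big(\tilde\varphi(v)\la w\ra^{-\ep}+\tilde\varphi(w)\la v\ra^{-\ep}\big).
\]

By Lemma \ref{weight} and \eqref{slow}, the integrals of $\varphi_1,\varphi_2,\tilde\varphi$ against $\mu^n_\tau$ are Lipschitz on $[-\tau_0,0]$, uniformly in $n$. At $\tau=0$ the first two have positive limits and the third tends to zero. Hence there are $c',\tau'>0$ such that $\frac d{d\tau}\int\varphi\,d\mu^n_\tau\ge c'$ on $[-\tau',0]$ for all large $n$. This gives $\int\varphi\,d\mu^n_0\ge c'\tau'$, which contradicts $\int\varphi\,d\mu=0$.
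\end{proof}

\subsection{Proof of Lemma \ref{good}}

Let $a\le s/4$. For small $\rho$, all triples $(\tau,y,r)$ with $t_0/2\le\tau\le T$, $|y|\le2\rho^{-a}$ and $r\le\rho^{1/2}$ are admissible. Put $\vartheta=\vartheta_0/(4C_*)$, and let $\delta$ be the reciprocal of a large integer, to be fixed below.

Consider nested grids of half-open cubes of side $r_j=\delta^{j-1}\rho^{1/2}$, $1\le j\le n$, where $n$ is the largest integer with $r_n\ge\rho$. Define
\[
E=\big\{x\in B_{\rho^{-a}}:\ \Theta(t,x,r_j)>\vartheta\ \text{ for all }1\le j\le n\big\},\qquad G=B_{\rho^{-a}}\setminus E .
\]

Let $Q$ be a cube of side $r=r_j$, $j<n$, that contains a point $x\in E$. Since $\beta<3$,
\[
\frac1{|Q|}\int_QM(t,y,\delta r)\,dy\le\delta^\beta\int\frac1{|Q|}\int_Q\Big|\frac{v-y}r\Big|^{-\beta}dy\,dF_t(v)\lesssim\delta^\beta M(t,x,r).
\]
By \eqref{Amono}, some $y\in Q$ satisfies $\Theta(t,y,\delta r)\lesssim\delta^{\beta-\ep}$. The same bound, up to the factor $C_*$, holds at all points of the cube $Q'$ of side $\delta r$ that contains $y$. We fix $\delta$ so small that this bound is at most $\vartheta$. Then $Q'$ does not meet $E$. On the other hand, Lemma \ref{dense} gives
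\[
F_t(Q')\gtrsim M(t,x,r)\gtrsim F_t(Q).
\]
The total mass of the cubes that meet $E$ therefore decreases by a fixed factor $1-c$ in each generation. Hence $F_t(E)\le(1-c)^{n-1}\lesssim\rho^a$ if $a$ is small enough.

Finally, let $x\in G$. Then $\Theta(t,x,r)\le\vartheta$ for some $r\in[\rho,\rho^{1/2}]$. By \eqref{slow}, $\Theta(\tau,x,r)\le4\vartheta$ for $t-\tau_0r^2\le\tau\le t$, and for small $\rho$ this interval contains $[t-\rho^3,t]$. So $\Theta(\tau,v,r)\le\vartheta_0$ for $|v-x|<\rho$, and Lemma \ref{dilute} gives \eqref{pot}. \qed

\section{Appendix}

We first describe the measures $\nu_z$. The jump $y=v'-v$ lies on the sphere $|y|^2+y\cdot z=0$, and $|y|=|z|\sin(\theta/2)$. If $\phi$ is the azimuth around $z$, the surface measure is $dS=|y|\,d|y|\,d\phi$, and the azimuthal mean of $y$ is $-|y|^2z/|z|^2$. By \eqref{ang},
\begin{equation}\label{nu}
\nu_z(dy)\sim|z|^{-\ep}|y|^{-2-2s}\,\one_{|y|\le|z|/\sqrt2}\,dS(y).
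\end{equation}
In particular $\nu_z(\{|y|>r\})\lesssim|z|^{-\ep}r^{-2s}\one_{|z|>r}$. Taylor's formula gives
\begin{equation}\label{small}
\Big|\int_{|y|\le r}\big(\Psi(y)-\Psi(0)\big)\nu_z(dy)\Big|\lesssim
\frac{\min\{r,|z|\}^{2-2s}}{|z|^{\ep}}\Big(\frac{|\nabla\Psi(0)|}{|z|}+\sup_{B_r}|\nabla^2\Psi|\Big).
\end{equation}
Taking $\Psi(y)=\varphi(v+y)+\varphi(w-y)$, we obtain
\begin{equation}\label{close}
|\cL\varphi(v,w)|\lesssim|v-w|^{\gamma+2}\sup_{B(v,|v-w|)}|\nabla^2\varphi| .
\end{equation}
These bounds show that $\cL\varphi$ is bounded for $\varphi\in C_b^2$, and continuous on the diagonal. Off the diagonal, continuity follows by dominated convergence. The constants here depend only on $K$ and $I$; in the next lemma they depend also on a lower bound for $2-\beta$.

\begin{lemm}\label{weight}
Let $0\le\beta<2$ and $|\nabla^j\varphi(v)|\le\la v\ra^{-\beta-j}$ for $j\le2$. Then
\[
|L_w\varphi(v)|\lesssim|v-w|^{-\ep}\la v\ra^{-\beta-2s}\qquad\text{if }|v-w|\ge\la v\ra/2,
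\]
and for all $v,w$,
\[
|\cL\varphi(v,w)|\lesssim\la v\ra^{-\beta-2s}\la w\ra^{-\ep}+\la w\ra^{-\beta-2s}\la v\ra^{-\ep}.
\]
\end{lemm}

\begin{proof}
Put $R=\la v\ra$ and let $|v-w|\ge R/2$. The jumps $|y|\le R/2$ are estimated by \eqref{small}. The other jumps have total rate $O(|v-w|^{-\ep}R^{-2s})$, which is enough except for the term $\varphi(v')$ with $\la v'\ra<R/2$. The part of any sphere inside a ball of radius $r$ has area $O(r^2)$. So by \eqref{nu} this term is bounded by
\[
C|v-w|^{-\ep}R^{-2-2s}\int_{|v'|\le R}\la v'\ra^{-\beta}dS\lesssim|v-w|^{-\ep}R^{-\beta-2s}.
\]
This proves the first bound, and the second one when $|v-w|\ge\frac12\max\{\la v\ra,\la w\ra\}$. Otherwise $\la v\ra\sim\la w\ra$, and \eqref{close} gives $|\cL\varphi|\lesssim\la v\ra^{\gamma-\beta}$.
\end{proof}

\begin{lemm}\label{super}
Let $0<\beta<2-2s$ and $\omega(v)=\la v\ra^{-\beta}$. There are $c,N_0>0$ such that
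\[
L_w\omega(v)\le-c|v-w|^{-\ep}\la v\ra^{-\beta-2s}\qquad\text{if }|v-w|\ge N_0\la v\ra .
\]
\end{lemm}

\begin{proof}
On $\RR^2$ we have $(-\Delta)^s|y|^{-\beta}=c|y|^{-\beta-2s}$ with $c>0$, because $0<\beta<2-2s$; see \cite{L}. For $k>0$, the function $(|y|^2+k^2)^{-\beta/2}$ is the convolution of $|y|^{-\beta}$ with the Poisson kernel $c\,k^{2-\beta}(|y|^2+k^2)^{\beta/2-2}$; see \cite{CS}. Hence
\begin{equation}\label{plane}
(-\Delta)^s(|y|^2+k^2)^{-\beta/2}>0\qquad\text{for }y\in\RR^2,\quad (y,k)\ne0 .
\end{equation}

Take a sequence of pairs with $|z|/R\to\infty$, where $z=v-w$ and $R=\la v\ra$. We may assume that $v/R$, $1/R$ and $z/|z|$ converge. After the substitution $y\mapsto Ry$,
\[
|z|^\ep R^{\beta+2s}L_w\omega(v)=\int\Big[\big(|y+v/R|^2+R^{-2}\big)^{-\beta/2}-1\Big]\tilde\nu(dy).
\]
By \eqref{ang}, the rescaled measures $\tilde\nu$ converge to a positive multiple of $|y|^{-2-2s}dS$ on a plane through the origin. The regions $|y|\le r$ and $|y|\ge1/r$ contribute $O(r^{2-2s})$ and $O(r^{2s})$, uniformly. On the remaining region the integrand is uniformly integrable for $dS$, since $\beta<2$. So the integrals converge. The limit is a negative multiple of the expression in \eqref{plane} at a point with $|y|^2+k^2=1$. Every such sequence thus has a subsequence with a negative limit, which proves the lemma.
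\end{proof}

The next lemma compares the true jumps with the frozen jumps \eqref{Tz}. As in \cite{T}, they are matched by a small rotation.

\begin{lemm}\label{freeze}
Let $0<h<\ell\le1$, $0<\kappa\le s$ and $\ep+\kappa\le2$. Suppose that $|\nabla^j\psi|\le h^{-j}$ on $B(v,2\ell)$ for $j\le3$. For $x,w\in\RR^3$ put $z=v-w$, $z_0=x-w$ and $D=\ell+|v-x|$. Then
\begin{multline*}
\Big|\tfrac12\one_{|z|\le h}\cL\psi(v,w)+\one_{|z|>h}T_z\psi(v)-\one_{|z_0|>\ell}T_{z_0}\psi(v)\Big|\\
\lesssim h^{-2s}\ell^\kappa(D/\ell)^2\max\{h,|z|\}^{-\ep-\kappa}.
\end{multline*}
\end{lemm}

\begin{proof}
Splitting the jumps at $|y|=h$, we see from \eqref{small} that $|T_z\psi(v)|\lesssim|z|^{-\ep}h^{-2s}$ for $|z|>h$. By \eqref{close}, $|\cL\psi|\lesssim h^\gamma$ for $|z|\le h$. If $|z_0|<2D$, then $\max\{h,|z|\}\le3D$, and these bounds suffice for each of the three terms separately.

Let $|z_0|\ge2D$ and put $\eta=|v-x|/|z_0|\le1/2$. Then $|z|\sim|z_0|$ and $|z|>h$. There is a similarity $S=kO$, with $O$ a rotation, such that $Sz_0=z$ and $|S-\mathrm{Id}|\lesssim\eta$. The measure $\nu_z$ is $k^\gamma$ times the image of $\nu_{z_0}$ under $S$. Thus
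\[
T_z\psi(v)=k^\gamma\int_{|y|\le\ell/k}\big(\psi(v+Sy)-\psi(v)\big)\nu_{z_0}(dy).
\]
Replacing $k^\gamma$ by $1$ and $\ell/k$ by $\ell$ costs $O(\eta|z|^{-\ep}h^{-2s})$.

It remains to integrate $\Psi(y)=\psi(v+Sy)-\psi(v+y)$ over $|y|\le\ell$. On $B_h$ we have $|\nabla^j\Psi|\lesssim\eta h^{-j}$ for $j\le 2$, and we use \eqref{small}. Outside $B_h$ we use
\[
|\Psi|\lesssim\min\{1,\eta|y|/h\}\le(\eta|y|/h)^s .
\]
The total error is $O(\eta^s|z|^{-\ep}h^{-2s})$, and $\eta^s\lesssim(D/|z|)^\kappa$.
\end{proof}

We also use the following geometric fact, which is \cite[Lemma 4.1]{F}. Let $\Sigma$ be the support of a measure and suppose that it has at least two points. Then
\begin{equation}\label{geo}
\text{if $\Sigma$ contains the sphere with diameter $[v,w]$ for all $v,w\in\Sigma$, then $\Sigma=\RR^3$.}
\end{equation}

\begin{prop}\label{basic}
Let $F_t$ be a measure solution. For every $\alpha>0$,
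\[
\int\la v\ra^\alpha dF_t\le e^{C_\alpha t}\int\la v\ra^\alpha dF_0 .
\]
Suppose that $F_0$ is not a Dirac mass. Then for every $T>0$ there are $r_0\in(0,1]$ and $R_0,c>0$ such that
\begin{equation}\label{point}
F_t\big(B_{R_0}\setminus B(x,3r_0)\big)\ge c\qquad\text{for all }x\in\RR^3,\ t\in[0,T].
\end{equation}
Moreover, for $0<t_0<T$ there are $R_1,c>0$ such that, for all straight lines $\Gamma$,
\begin{equation}\label{line}
F_t\big(\{w\in B_{R_1}:\dist(w,\Gamma)\ge c\}\big)\ge c\qquad\text{for all }t\in[t_0/2,T].
\end{equation}
\end{prop}

\begin{proof}
Let $W=\la v\ra^\alpha/(1+\delta\la v\ra^\alpha)$. Uniformly in $\delta>0$, we have $|\nabla^jW|\lesssim\la v\ra^{-j}W$ for $j\le2$, and $W(v')\lesssim W(v)+W(w)$. The splitting used for Lemma \ref{weight} gives $|\cL W|\lesssim W(v)+W(w)$. We apply Gronwall's lemma and let $\delta\to0$ to get the moment bound.

Next let $\varphi\in C_b^2$ be equal to $|v-x|^2$ on $B(x,1)$ and at least $1$ elsewhere. Then $\cL\varphi$ is bounded, and it vanishes when $v,w\in B(x,1/2)$. Hence $|\cL\varphi|\lesssim\varphi(v)+\varphi(w)$, and so
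\[
\int\varphi\,dF_t\ge e^{-Ct}\int\varphi\,dF_0>0 .
\]
Since $x$ is arbitrary, no $F_t$ is a Dirac mass.

Now let $t>0$, and let $0\le\varphi\in C_c^\infty$ be supported away from $\supp F_t$. The $C^1$ function $\tau\mapsto\int\varphi\,dF_\tau$ has a minimum at $t$, so $\iint\cL\varphi\,dF_tdF_t=0$. On $(\supp F_t)^2$ the continuous function $\cL\varphi$ is nonnegative, and therefore zero. By \eqref{geo}, $\supp F_t=\RR^3$.

Thus every $F_t$ charges two open balls with disjoint closures. For $t>0$ it charges three open balls whose closures no line meets simultaneously. By weak continuity, the masses of these balls stay bounded below at nearby times. A finite covering of the time interval gives \eqref{point} and \eqref{line}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADVW} R. Alexandre, L. Desvillettes, C. Villani and B. Wennberg, Entropy dissipation and long-range interactions, Arch. Ration. Mech. Anal. 152 (2000), 327--355.

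\bibitem{AMUXY} R. Alexandre, Y. Morimoto, S. Ukai, C.-J. Xu and T. Yang, Smoothing effect of weak solutions for the spatially homogeneous Boltzmann equation without angular cutoff, Kyoto J. Math. 52 (2012), 433--463.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier--Stokes equations, Comm. Pure Appl. Math. 35 (1982), 771--831.

\bibitem{CS} L. Caffarelli and L. Silvestre, An extension problem related to the fractional Laplacian, Comm. Partial Differential Equations 32 (2007), 1245--1260.

\bibitem{DR} A. Debussche and M. Romito, Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise, Probab. Theory Related Fields 158 (2014), 575--596.

\bibitem{DGJ} T. Dong, S. Guo and J. Ji, Uniqueness for the spatially homogeneous Boltzmann equation in critical Sobolev spaces, arXiv:2608.22579.

\bibitem{F} N. Fournier, Finiteness of entropy for the homogeneous Boltzmann equation with measure initial condition, Ann. Appl. Probab. 25 (2015), 860--897.

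\bibitem{FG} N. Fournier and H. Gu\'erin, On the uniqueness for the spatially homogeneous Boltzmann equation with a strong angular singularity, J. Stat. Phys. 131 (2008), 749--781.

\bibitem{FP} N. Fournier and J. Printems, Absolute continuity for some one-dimensional processes, Bernoulli 16 (2010), 343--360.

\bibitem{GIS} F. Golse, C. Imbert and L. Silvestre, Partial regularity in time for the space-homogeneous Boltzmann equation with very soft potentials, arXiv:2312.11079.

\bibitem{ISV} C. Imbert, L. Silvestre and C. Villani, On the monotonicity of the Fisher information for the Boltzmann equation, arXiv:2409.01183.

\bibitem{L} N. S. Landkof, Foundations of Modern Potential Theory, Springer, 1972.

\bibitem{MWY1} Y. Morimoto, S. Wang and T. Yang, A new characterization and global regularity of infinite energy solutions to the homogeneous Boltzmann equation, J. Math. Pures Appl. 103 (2015), 809--829.

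\bibitem{MWY2} Y. Morimoto, S. Wang and T. Yang, Measure valued solutions to the spatially homogeneous Boltzmann equation without angular cutoff, J. Stat. Phys. 165 (2016), 866--906.

\bibitem{MY} Y. Morimoto and T. Yang, Villani conjecture on smoothing effect of the homogeneous Boltzmann equation with measure initial datum, arXiv:1210.0296.

\bibitem{PW} A. Pulvirenti and B. Wennberg, A Maxwellian lower bound for solutions to the Boltzmann equation, Comm. Math. Phys. 183 (1997), 145--160.

\bibitem{T} H. Tanaka, Probabilistic treatment of the Boltzmann equation of Maxwellian molecules, Z. Wahrsch. Verw. Gebiete 46 (1978), 67--105.

\bibitem{TW} Y. Tu and S. Wang, On the Villani conjecture for measure-valued solutions to the homogeneous Boltzmann equation with Debye--Yukawa potential, arXiv:2611.39104.

\bibitem{V} C. Villani, On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, Arch. Ration. Mech. Anal. 143 (1998), 273--307.

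\end{thebibliography}
\end{document}
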